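\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}

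\begin{document}
\title{Algebraically Closed Fields in Griffiths Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ we exhibit a smooth projective surface $S$ over $\Fp$ such that the $p$-torsion of $\Griff^2(S\times S)$, as a ring under composition, contains the algebra of square matrices of size $p-1$ over $\Fp$. This yields an integral Chow motive with no $\ell$-adic, crystalline or de Rham cohomology whose endomorphism ring is $\Fp$. As a consequence, the motive of a surface with coefficients in a field need not be a finite sum of indecomposable motives.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field. The Griffiths group $\Griff^i(X)$ measures the gap between homological and algebraic equivalence in codimension $i$. In characteristic $p$ we call a cycle homologically trivial if its integral crystalline class and all its integral $\ell$-adic classes, $\ell\neq p$, are zero.

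Griffiths \cite{griffiths} showed that these groups can be nonzero, and Clemens \cite{clemens} that they can have infinite rank. Schoen \cite{schoen} found torsion in them. Building on Totaro's theorem \cite{totaro}, Schreieder \cite{schreieder} constructed complex varieties whose Griffiths groups have infinite $2$-torsion, and Alexandrou \cite{alexandrou} obtained infinitely many elements of any order $n\geq2$. For $p$-primary torsion in characteristic $p$, see Gordon--Joshi \cite{GJ}.

It is natural to ask whether infinite torsion can affect the way a motive decomposes. The cycles of \cite{schreieder,alexandrou} cannot: they are exterior products with a torsion divisor class, so every self-correspondence that factors through one of them has square zero. Recently, Ottem \cite[Proposition 3.1]{ottem} gave a complex threefold with a nonzero homologically trivial projector. For surfaces, the Merkurjev--Suslin theorem \cite{MS} imposes strong restrictions. A summand of the motive of a surface that is killed by an integer prime to the characteristic has a finite endomorphism ring, and it is zero if its cohomology is zero; see \cite{GO,vishik,HN} for the theory of such summands. We show that both conclusions fail at the characteristic, and that they do so simultaneously.

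\begin{theorem}\label{thm:main}
Let $p$ be an odd prime and let $k=\Fp$. There are a smooth projective surface $S$ over $k$ and a projector $e\in\CH^2(S\times S)$ of order $p$ such that the ring $\Lambda:=e\circ\CH^2(S\times S)\circ e$ has the following properties:
\begin{enumerate}
\item every element of $\Lambda$ is homologically trivial;
\item the action on regular $2$-forms is a bijection $\Lambda\to\End_kH^0(S,\Omega_S^2)$, and $\Lambda\simeq\Mat_{p-1}(k)$ as a ring;
\item $\Lambda$ maps isomorphically onto a direct summand of $\Griff^2(S\times S)$.
\end{enumerate}
\end{theorem}

The surface is a classical one, namely the total space of Moret-Bailly's pencil of supersingular curves of genus two \cite{MB}. The theorem says that every linear endomorphism of its space of $2$-forms is induced by a homologically trivial torsion cycle. A projector of rank one in $\Lambda$ gives the following.

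\begin{corollary}\label{cor:phantom}
The integral Chow motive of $S$ has a direct summand $T$, defined over a finite field, whose $\ell$-adic, crystalline and de Rham cohomology vanish integrally and whose endomorphism ring over $k$ is $\End(T)\simeq\Fp$.
\end{corollary}

The Krull--Schmidt principle asserts that a motive is a finite direct sum of indecomposable motives in a unique way. With finite coefficients it holds for geometrically split varieties that satisfy Rost nilpotence \cite{CM,karpenko}. With integral coefficients, uniqueness is known to fail \cite{CM}. To our knowledge, the next result is the first in which \emph{existence} fails.

\begin{corollary}\label{cor:KS}
With coefficients in $\F_{p^n}$, the motive $T$ is the direct sum of $n$ pairwise non-isomorphic indecomposable motives. With coefficients in an algebraically closed field $\F$ of characteristic $p$, the direct summands of $T$ correspond to the open and closed subsets of a Cantor set. In particular, $T_\F$ has no indecomposable summand, and the motive of $S$ with coefficients in $\F$ is not a finite direct sum of indecomposable motives.
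\end{corollary}

The results of \cite{schreieder,alexandrou} rest on the injectivity of exterior product maps. For $T$, such an injectivity would contradict the motivic Bass conjecture, which predicts that Chow groups of smooth varieties over finite fields are finitely generated (see \cite{kahn}).

\begin{corollary}\label{cor:bass}
At least one of the following holds:
\begin{enumerate}
\item for a model $S_0$ of $S$ over a finite field, the group $\CH^4(S_0^4)$ has infinite torsion;
\item with coefficients in some finite field, $T$ has nonzero direct summands $T'$ and $T''$ with $T'\otimes T''=0$.
\end{enumerate}
\end{corollary}

We expect the second alternative to hold, but we do not prove it. Our method is specific to characteristic $p$. It also leaves open whether a motive with integral or finite coefficients can fail to be a finite sum of indecomposable ones.

\subsection{Special correspondences on an elliptic curve}
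The cycles in Theorem \ref{thm:main} come from the following statement about curves.

\begin{theorem}\label{thm:curves}
Let $E$ be a supersingular elliptic curve over $k=\Fp$, with $p$ odd, and let $\omega\neq0$ be a regular $1$-form on $E$. Let $q=p^r$ with $r\geq2$, and let $C$ be the smooth projective curve $v^2=u^{q+1}+1$. There is $\lambda\in k^*$ such that for every $\mu\in\F_{q^2}^*$ one can find finite separable morphisms $\phi_1,\phi_2\colon C\to E$ and a function $c\in k(C)^*$ with
\[
\phi_2^*\omega=c^p\,\phi_1^*\omega\qquad\text{and}\qquad\Tr_{\phi_1}(c^2)=\mu^2\lambda .
\]
\end{theorem}

\subsection{Outline of the main arguments}
The Jacobian of Moret-Bailly's pencil is a threefold $X$. It carries a rational function $z$ and two maps $\pi_1,\pi_2\colon X\to E$ with $\pi_2^*\omega=z^p\pi_1^*\omega$, and birationally it is defined by this relation. The curves of Theorem \ref{thm:curves} satisfy a relation of the same shape, and two such relations can be composed. This gives a self-correspondence of $X$ that replaces $z$ by $cz$, and so multiplies the regular form $z^2\pi_1^*\omega$ by $\Tr(c^2)$. These scalars generate $\Fp$. Combined with the action of $\mathrm{SL}_2(\Z)$ on $X$, they produce all endomorphisms of $H^0(S,\Omega^2_S)$.

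The group $\CH^2(S\times S)$ is finitely generated modulo torsion, so torsion cycles already suffice for this. They are homologically trivial because the crystalline cohomology of $S$ is torsion free. Finally, an upper bound for $\Lambda$ follows from the description of $p$-torsion cycles by logarithmic $2$-forms, in the spirit of Colliot-Th\'el\`ene--Sansuc--Soul\'e \cite{CSS}. The use of regular forms to detect correspondences in characteristic $p$ follows \cite{CR,totaro-hyp,ottem}.

\section{Preliminaries}

\subsection{Notations}
Throughout, $p$ is an odd prime, $k=\Fp$, and $W$ is the ring of Witt vectors of $k$. Differential forms are taken over $k$ unless another base is indicated. For an abelian group $G$, we write $G[n]$ for the $n$-torsion and $G[p^\infty]$ for the $p$-primary torsion.

\subsection{Chow motives}
We use covariant Chow motives, so that
\[
\Hom(M(X)(a),M(Y)(b))=\CH_{\dim X+a-b}(X\times Y).
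\]
For motives with coefficients in a field $\F$, these groups are tensored with $\F$ before projectors are split. The transpose of a correspondence $\Gamma$ is denoted by ${}^t\Gamma$. For a surface $S$ and $x,\Gamma,\Gamma'\in\CH^2(S\times S)$, Lieberman's formula reads
\begin{equation}\label{eq:lieberman}
(\Gamma\times{}^t\Gamma')^*x=\Gamma'\circ x\circ\Gamma .
\end{equation}

\subsection{Correspondences and differential forms}
A morphism $\Gamma\colon M(X)\to M(Y)$ induces $k$-linear maps $\Gamma^*\colon H^b(Y,\Omega^a)\to H^b(X,\Omega^a)$, compatible with composition and with the K\"unneth formula \cite{CR}. A cycle of codimension $i$ has a class in the hypercohomology of $\Omega^{\geq i}$ that induces both its Hodge class and its de Rham class, and the latter is the reduction of its integral crystalline class \cite{gros}. Hence $\Gamma$ acts on the Hodge--de Rham spectral sequence. In particular, $\Gamma^*$ commutes with $d$.

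Let $L$ be a finite \'etale $k(X)$-algebra and let $\beta\colon\Spec L\to Y$ be a $k$-morphism. These data define a zero-cycle on $Y_{k(X)}$, whose closure is a correspondence $\Gamma\colon M(X)\to M(Y)$. For every regular form $\eta$ on $Y$, we have at the generic point of $X$
\begin{equation}\label{eq:trace}
\Gamma^*\eta=\Tr_{L/k(X)}(\beta^*\eta).
\end{equation}

\subsection{Torsion in codimension two}
We need two known results.

\begin{theorem}[{\cite{CSS}}]\label{thm:CSS}
If $Y$ is a smooth projective geometrically connected variety over a finite field, then $\CH^2(Y)_{\tors}$ is finite.
\end{theorem}

Let $Z^a$ and $B^a$ be the Nisnevich sheaves of closed and of locally exact $a$-forms. Let $\nu$ and $\mathcal J$ be the kernel and the image of $1-\mathrm C\colon Z^2\to\Omega^2$, where $\mathrm C$ is the Cartier operator. We have exact sequences of Nisnevich sheaves
\begin{equation}\label{eq:sheaves}
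0\to Z^2\to\Omega^2\xrightarrow{d}B^3\to0,\qquad 0\to\nu\to Z^2\to\mathcal J\to0 .
\end{equation}

\begin{theorem}[{\cite{GL,BRS}}]\label{thm:log}
Let $Y$ be a smooth projective variety over $k$. The ring $\End(M(Y))$ acts on the Nisnevich cohomology of the sheaves in \eqref{eq:sheaves}. The action is compatible with the long exact sequences and with the inclusions $B^3\subset\Omega^3$ and $\mathcal J\subset\Omega^2$. Moreover, there is an equivariant surjection
\[
H^1(Y,\nu)\longrightarrow\CH^2(Y)[p].
\]
\end{theorem}

\begin{proof}
All these sheaves are reciprocity sheaves, and $d$, $\mathrm C$ and $d\log$ respect transfers \cite[\S11]{BRS}. Finite correspondences therefore act on the long exact sequences \cite[Lecture 13]{MVW}. Every element of $\End(M(Y))$ is represented by a finite correspondence \cite[Theorem 7.1]{FV}. By \cite[\S9]{BRS}, the action depends only on the rational equivalence class, and on Hodge cohomology it is the action recalled above.

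By \cite{GL}, the map $d\log$ gives $\Z/p(2)\simeq\nu[-2]$. Thus $H^1(Y,\nu)$ is the motivic cohomology group $H^3(Y,\Z/p(2))$. The Bockstein map sends this group onto the $p$-torsion of $H^4(Y,\Z(2))=\CH^2(Y)$.
\end{proof}

\section{The Moret-Bailly surface}\label{sec:surface}

Let $E_0$ be a supersingular elliptic curve over $k$. We take it to be defined over $\F_p$, with Frobenius endomorphism of square $-p$. Let $E=E_0^{(p)}$, so that $k(E)=k(E_0)^p$. The Cartier operator kills the regular forms on $E_0$, so there is $g\in k(E_0)$ such that $dg$ is regular and nonzero. Put $f:=g^p\in k(E)$. Then $\omega:=df\in\Omega^1_{k(E)}$ is a nonzero regular form on $E$.

Let $\partial$ be the invariant vector field on $E_0$ with $\partial g=1$; it satisfies $\partial^p=0$. Identify $\PP^1$ with the space of lines in $\Lie(E_0^2)$, the point with coordinate $z$ being the line spanned by $\partial_1+z\partial_2$. The tautological line bundle is the Lie algebra of a subgroup scheme of height one in $E_0^2\times\PP^1$. The quotient is an abelian scheme $X\to\PP^1$, and $X$ is a smooth projective threefold.

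The Frobenius of $E_0^2$ factors through $X$ and gives morphisms $\pi_1,\pi_2\colon X\to E$ that are homomorphisms on the fibres. Write $f_i=\pi_i^*f$ and $\omega_i=\pi_i^*\omega$. The field $k(X)$ is the kernel of $\partial_1+z\partial_2$ on $k(E_0^2)(z)$. It has degree $p$ over $k(E^2)(z)$ and contains $w:=g_2-zg_1$, where $g_i$ denotes $g$ on the $i$-th factor. Hence
\begin{equation}\label{eq:field}
k(X)=k(E^2)(z,w),\qquad w^p=f_2-z^pf_1 .
\end{equation}
In particular, $\omega_2=z^p\omega_1$. Also, $k(X)$ is finite and separable over $k(z,f_1,w)$, so $\omega_1$ is nonzero as a relative form on $X/\PP^1$. The forms
\[
\eta_i:=z^i\omega_1=z^{i-p}\omega_2,\qquad 0\leq i\leq p,
\]
are regular on $X$: the first expression is regular where $z\neq\infty$, and the second where $z\neq0$.

\begin{theorem}[{\cite{MB}, see also \cite{pieper}}]\label{thm:MB}
We have $\Lie(X/\PP^1)\simeq\OO(1)\oplus\OO(-p)$. There is a relative effective divisor on $X/\PP^1$ that defines a principal polarization and is a stable curve of genus two with smooth generic fibre.
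\end{theorem}

Let $S$ be the minimal desingularization of this divisor, with its morphisms $j\colon S\to X$ and $\rho\colon S\to\PP^1$. Then $\rho$ is semistable with Jacobian $X/\PP^1$. We write $K=k(z)$ and denote the generic fibre of $\rho$ by $\Theta$. The pull-backs of $\omega_1$ and $\eta_i$ to $S$ keep their names. Finally, we set
\[
R:=\CH^2(S\times S)=\End(M(S)),\qquad V:=H^0(S,\Omega^2_S).
\]

\begin{proposition}\label{prop:invariants}
The following assertions hold.
\begin{enumerate}
\item The forms $\eta_0,\dots,\eta_p$ are a basis of $H^0(S,\Omega^1)$, and $d\eta_1,\dots,d\eta_{p-1}$ are a basis of $V$.
\item The crystalline cohomology of $S$ is torsion free.
\item In the spectral sequence $E_1^{a,b}=H^b(S,\Omega^a)\Rightarrow H_{\dR}^{a+b}(S)$, we have $E_1^{a,1}=E_\infty^{a,1}$ and $E_2^{a,0}=E_\infty^{a,0}$ for all $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:MB}, $R^1\rho_*\OO_S\simeq\OO(1)\oplus\OO(-p)$ and $\rho_*\omega_{S/\PP^1}\simeq\OO(-1)\oplus\OO(p)$. Thus $h^1(\OO_S)=2$ and $\dim V=p-1$. As the fibres are reduced, the sequence $0\to\rho^*\Omega^1_{\PP^1}\to\Omega^1_S\to\omega_{S/\PP^1}$ is exact, and so $h^0(\Omega_S^1)\leq p+1$. A nonzero invariant form on a Jacobian is nonzero on the curve, so $dz\wedge\omega_1\neq0$ on $S$. Since $d\eta_i=iz^{i-1}dz\wedge\omega_1$, assertion (1) follows. We also see that the closed regular $1$-forms are spanned by $\eta_0$ and $\eta_p$.

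The spectral sequence now gives $h^1_{\dR}\leq2+2$. On the other hand, the image of $S$ in $E^2$ generates $E^2$, so $b_1\geq4$. As $h^1_{\dR}\geq b_1$, Poincar\'e duality yields
\[
b_1=h^1_{\dR}=4=h^3_{\dR}=b_3 .
\]
The exact sequences $0\to H^n_{\cris}/p\to H^n_{\dR}\to H^{n+1}_{\cris}[p]\to0$ for $n=1,3$ then prove (2).

Since $h^1_{\dR}=4$, all differentials leaving the position $(0,1)$ vanish. The map $d\colon E_1^{1,0}\to E_1^{2,0}$ is onto, so its Serre dual $E_1^{0,2}\to E_1^{1,2}$ is injective and $\dim E_\infty^{1,2}\leq2$. Since $h^3_{\dR}=4$ and $\dim E_1^{2,1}=2$, all differentials arriving at $(2,1)$ vanish as well. This proves (3).
\end{proof}

\begin{corollary}\label{cor:torsion}
Every element of $R[p^\infty]$ is homologically trivial and has zero de Rham class. If $e\in R[p^\infty]$ is a projector, then $e^*$ kills $H^0(S,\OO)$ and all $H^1(S,\Omega^a)$, and $d\colon e^*H^0(S,\Omega^1)\to e^*V$ is bijective.
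\end{corollary}

\begin{proof}
The $\ell$-adic classes vanish because $p$ is a unit in $\Z_\ell$. By the K\"unneth formula, $H^4_{\cris}(S\times S/W)$ is torsion free, so the crystalline and de Rham classes vanish. Hence $e^*$ cuts out a direct summand of the Hodge--de Rham spectral sequence with zero abutment. Now apply Proposition \ref{prop:invariants}(3).
\end{proof}

The next lemma is a decomposition of the diagonal in the style of Bloch--Srinivas \cite{BS}.

\begin{lemma}\label{lem:diagonal}
One can write $p\Delta_S=\sum_{i=1}^n\beta_i\circ\alpha_i$ with $\alpha_i\colon M(S)\to N_i$ and $\beta_i\colon N_i\to M(S)$, where each $N_i$ is of the form $M(B)$ or $M(B)(1)$ for a smooth projective curve $B$. Consequently, $R/R_{\tors}$ is a finitely generated abelian group.
\end{lemma}

\begin{proof}
The embedding $j\colon\Theta\to X_K$ extends to a homomorphism $\Pic_{\Theta/K}\to X_K$ that is an isomorphism on each component. Let $\mathfrak o$ be the class of degree one that maps to zero. By Tsen's theorem it is represented by a divisor on $\Theta$. Under $X_K\simeq\Pic^0_{\Theta/K}$, the map $j$ becomes $P\mapsto P-\mathfrak o$.

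The quotient map $E_{0,K}^2\to X_K$ has degree $p$. Hence there are homomorphisms $\psi_i\colon E_{0,K}\to X_K$ and $\psi_i'\colon X_K\to E_{0,K}$ with $\psi_1\psi_1'+\psi_2\psi_2'=p$. Since $\Theta$ has a divisor of degree one, $\psi_i$ is induced by a divisor $D_i$ on $E_{0,K}\times_K\Theta$. For the generic point $\delta\in\Theta(k(S))$ we obtain
\[
p\,\delta=p\,\mathfrak o+\sum_{i=1}^2(D_i)_*\bigl(\psi_i'j(\delta)\bigr)\quad\text{in }\Pic(\Theta\times_Kk(S)).
\]
Push this identity forward to $\CH_0(S_{k(S)})$. The left side is the generic fibre of $p\Delta_S$. The terms on the right are the generic fibres of correspondences that factor through $M(\PP^1)$ or through $M(E_0\times\PP^1)=M(E_0)\oplus M(E_0)(1)$. By the localization sequence, $p\Delta_S$ differs from their sum by a cycle supported on $D\times S$, where $D\subset S$ is a possibly reducible curve. Such a cycle lifts to $\tilde D\times S$, with $\tilde D$ the normalization of $D$, and so factors through $M(\tilde D)(1)$. This proves the first assertion.

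Each $\Hom(N_i,N_m)$ is a Chow group of a product of two curves. Over $k=\Fp$ such a group is finitely generated modulo torsion, because the $k$-points of abelian varieties are torsion. If all $\alpha_m\Gamma\beta_i$ are torsion, then so is $p^2\Gamma=\sum_{i,m}\beta_m\alpha_m\Gamma\beta_i\alpha_i$. Hence $\Gamma\mapsto(\alpha_m\Gamma\beta_i)_{i,m}$ embeds $R/R_{\tors}$ into a finitely generated group.
\end{proof}

\section{Maps to a supersingular elliptic curve}\label{sec:curves}

In this section we prove Theorem \ref{thm:curves}. Fix $r\geq2$, and put $q=p^r$ and $N=q+1$. The curve $C\colon v^2=u^N+1$ is a quotient of the Hermitian curve $y^N=u^N+1$. The latter is maximal over $\F_{q^2}$, so the $q^2$-Frobenius of the Jacobian $J$ of $C$ is $-q$. By Tate's theorem \cite{tate}, $J$ is isogenous over $k$ to a power of $E$.

The forms
\[
\tau_a:=u^{a-1}\,du/v,\qquad 0<a<N/2,
\]
are a basis of $H^0(C,\Omega^1)$. A root of unity $\zeta\in\mu_N(k)$ acts on $C$ by $u\mapsto\zeta u$ and multiplies $\tau_a$ by $\zeta^a$. Call $a\in\Z/N$ \emph{positive} if it has a representative with $0<a<N/2$, and \emph{negative} if $-a$ is positive. Call $a$ \emph{good} if $a,pa,\dots,p^{r-1}a$ are all positive.

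\begin{lemma}\label{lem:good}
Let $a$ be good. There is $\kappa\in k^*$ such that for every $\mu\in\F_{q^2}^*$ there is a morphism $\phi\colon C\to E$ with
\[
\phi^*\omega=\mu^p\kappa\,\tau_a\qquad\text{and}\qquad\Tr_\phi(\tau_{p^{r-1}a})\neq0 .
\]
\end{lemma}

\begin{proof}
Decompose $D:=H^1_{\cris}(C/W)=\bigoplus_bD_b$ into eigenspaces for $\mu_N$. The positive characters occur once each in $H^0(C,\Omega^1)$, and the negative ones once each in $H^1(C,\OO)$. So $D_b$ has rank one if $b$ is positive or negative, and is zero otherwise. We have $pD\subset FD$, and the kernel of the Frobenius $F$ on $D/p=H^1_{\dR}(C)$ is $H^0(C,\Omega^1)$. Therefore
\[
FD_b=pD_{pb}\ \text{ for $b$ positive},\qquad FD_b=D_{pb}\ \text{ for $b$ negative}.
\]

The module $H^1_{\cris}(E/W)$ has a basis $\theta,F\theta$ with $F^2\theta=p\theta$. Modulo $p$, the element $F\theta$ is a nonzero multiple of $\omega$, and $\theta$ maps to a generator $\bar\theta$ of $H^1(E,\OO)$. The map
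\[
\Hom(J,E)\otimes\Z_p\longrightarrow\Hom_F(H^1_{\cris}(E/W),D)=\{\xi\in D\mid F^2\xi=p\xi\}
\]
is injective with torsion free cokernel. It is bijective because both sides have rank $4\dim J$. Hence for every $\xi\in D$ with $F^2\xi=p\xi$ there is a morphism $\phi\colon C\to E$ with $\phi^*\theta\equiv\xi\pmod p$.

Put $b:=p^{-1}a=-p^{r-1}a\in\Z/N$. As $p^r=-1$ in $\Z/N$, the class $p^nb$ is positive for $1\leq n\leq r$, and negative for $n=0$ and for $r<n<2r$. It follows that
\begin{equation}\label{eq:valuations}
F^nD_b=p^{\min(n-1,\,r)}D_{p^nb}\qquad(1\leq n\leq2r).
\end{equation}
In particular, $p^{-r}F^{2r}$ is a semilinear bijection of $D_b$. As $k$ is algebraically closed, it fixes a generator $x_0$ of $D_b$. It also fixes $x:=[\mu]x_0$, where $[\mu]$ is the Teichm\"uller lift of $\mu$. Set
\[
\xi:=\sum_{i=0}^{r-1}p^{-i}F^{2i}x .
\]
Then $F^2\xi=p\xi$. By \eqref{eq:valuations}, the $i$-th term has valuation $\min(i-1,r-i)\geq0$ for $1\leq i\leq r-1$. Thus $\xi\in D$ and
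\[
\xi\equiv x+p^{-1}F^2x\pmod p .
\]
The $i$-th term of $F\xi$ has valuation $\min(i,r-i)$, so
\[
F\xi\equiv Fx=[\mu]^pFx_0\pmod p .
\]

Choose $\phi$ with $\phi^*\theta\equiv\xi$. Since $Fx_0$ generates $D_a$, the second congruence gives $\phi^*\omega=\mu^p\kappa\tau_a$ with $\kappa\in k^*$ independent of $\mu$.

The element $p^{-1}F^2x$ lies in $D_{pa}$, and $pa$ is positive because $r\geq2$. So this element maps to zero in $H^1(C,\OO)$, and $\phi^*\bar\theta$ generates the eigenspace of character $b$ in $H^1(C,\OO)$. Under Serre duality this line pairs nontrivially with $\tau_{-b}$. Hence
\[
\langle\bar\theta,\Tr_\phi\tau_{-b}\rangle=\langle\phi^*\bar\theta,\tau_{-b}\rangle\neq0,
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Put $s:=1+p+\dots+p^{r-2}$ and $a:=1+ps$. The class $1$ is good, since $p^{r-1}<N/2$. For $0\leq n\leq r-1$ we have
\[
p^na\equiv(p^n+\dots+p^{r-1})-(1+\dots+p^{n-1})\pmod N.
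\]
The right side is positive and at most $(q-1)/(p-1)<N/2$, so $a$ is good as well. Using $(p-1)s=p^{r-1}-1$, we find
\[
a+p(a-2s)=1+p+p(p-1)s=N .
\]
Hence $a-2s\equiv p^{r-1}a\pmod N$. Note also that $0<a-2s<N/2$.

Lemma \ref{lem:good} gives a morphism $\phi_1$ with $\phi_1^*\omega=\kappa_1\tau_a$ and $\Tr_{\phi_1}(\tau_{a-2s})=\lambda_1\omega$, where $\kappa_1,\lambda_1\in k^*$. It also gives $\kappa_2\in k^*$ and, for each $\mu$, a morphism $\phi_2$ with $\phi_2^*\omega=\mu^p\kappa_2\tau_1$. Both morphisms are finite and separable, because they do not kill $\omega$.

Let $\kappa^p=\kappa_2/\kappa_1$ and $c:=\mu\kappa u^{-s}$. Since $\tau_1=u^{-ps}\tau_a$, we have $\phi_2^*\omega=c^p\phi_1^*\omega$. Moreover,
\[
\Tr_{\phi_1}(c^2)\,\omega=\Tr_{\phi_1}(c^2\phi_1^*\omega)=\mu^2\kappa^2\kappa_1\Tr_{\phi_1}(\tau_{a-2s})=\mu^2\kappa^2\kappa_1\lambda_1\,\omega .
\]
The theorem holds with $\lambda=\kappa^2\kappa_1\lambda_1$.
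\end{proof}

\section{Realizing endomorphisms by cycles}

We return to the notation of \S\ref{sec:surface}. The aim of this section is the following existence result.

\begin{theorem}\label{thm:surjective}
The map $R[p^\infty]\to\End_k(V)$, $\Gamma\mapsto\Gamma^*$, is surjective.
\end{theorem}

We construct correspondences on $X$ and then transport them to $S$.

\begin{lemma}\label{lem:compose}
Let $(\phi_1,\phi_2,c)$ be as in Theorem \ref{thm:curves}. Then $\Tr_{\phi_1}(c^i)\in k$ for $0\leq i\leq p$, and there is $\Gamma\in\End(M(X))$ with
\[
\Gamma^*\eta_i=\Tr_{\phi_1}(c^i)\,\eta_i\qquad(0\leq i\leq p).
\]
\end{lemma}

\begin{proof}
The form $c^i\phi_1^*\omega=c^{i-p}\phi_2^*\omega$ is regular on $C$. So its trace $\Tr_{\phi_1}(c^i)\omega$ is regular on $E$, which proves the first assertion.

The function $\phi_2^*f-c^p\phi_1^*f$ has differential zero, so it equals $h^p$ for some $h\in k(C)$. Let $L:=k(X)\otimes_{k(E)}k(C)$, formed with respect to $\pi_2$ and $\phi_1$. This is a finite \'etale $k(X)$-algebra in which $f_2=\phi_1^*f$. Put
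\[
z':=cz,\qquad w':=cw+h .
\]
Then
\[
w'^p=c^p(f_2-z^pf_1)+\phi_2^*f-c^pf_2=\phi_2^*f-z'^pf_1 .
\]
The point $(\pi_1,\phi_2,z')$ sends $\Spec L$ to the generic point of $E^2\times\PP^1$. By \eqref{eq:field}, it lifts to a morphism $\beta\colon\Spec L\to X$ with $\beta^*w=w'$. We have $\beta^*\eta_i=z'^i\omega_1=c^i\eta_i$, and the lemma follows from \eqref{eq:trace}.
\end{proof}

\begin{lemma}\label{lem:transport}
There is $\Sigma\colon M(X)\to M(S)$ with $\Sigma^*j^*\eta_i=\eta_i$ for $0\leq i\leq p$.
\end{lemma}

\begin{proof}
The sum map $\Theta\times_K\Theta\to X_K$ identifies $k(X)$ with the function field of the symmetric square of $\Theta$. Thus the function field $L$ of $\Theta\times_K\Theta$ is a quadratic Galois extension of $k(X)$. Let $P,Q\colon\Spec L\to S$ be the two projections, and let $\Sigma$ be the correspondence defined by $P$. Since $\omega$ is invariant and $\pi_1$ is a homomorphism on $X_K$, formula \eqref{eq:trace} gives
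\[
\Sigma^*j^*\eta_i=z^i\bigl((\pi_1jP)^*\omega+(\pi_1jQ)^*\omega\bigr)=z^i\bigl(\pi_1(jP+jQ)\bigr)^*\omega=\eta_i
\]
in $\Omega^1_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surjective}]
Via $j^*$, identify $V$ with the space of forms $h(z)\,dz\wedge\omega_1$ on $X$, where $h$ is a polynomial of degree at most $p-2$. Suppose that $\Gamma\in\End(M(X))$ preserves this space. Since correspondences commute with $d$, Lemma \ref{lem:transport} shows that $\Sigma\circ\Gamma\circ j\in R$ acts on $V$ in the same way as $\Gamma$. Let $A\subset\End_k(V)=\Mat_{p-1}(k)$ be the image of $R$, written in the basis $d\eta_1,\dots,d\eta_{p-1}$.

A matrix $\gamma=(\gamma_{mn})\in\mathrm{SL}_2(\Z)$ acts on $E_0^2$, hence on $\PP^1$ and on $X$. We have
\[
\gamma^*z=\frac{\gamma_{21}+\gamma_{22}z}{\gamma_{11}+\gamma_{12}z},\qquad
\gamma^*\omega_1=\gamma_{11}\omega_1+\gamma_{12}\omega_2=(\gamma_{11}+\gamma_{12}z)^p\omega_1 .
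\]
So $\gamma$ acts on $V$ by $h\mapsto(\gamma_{11}+\gamma_{12}z)^{p-2}h(\gamma^*z)$. This is the $(p-2)$-th symmetric power of the standard representation of $\mathrm{SL}_2(\F_p)$, which is absolutely irreducible. By Burnside's theorem, $A\supset\Mat_{p-1}(\F_p)$. Hence $A=\Mat_{p-1}(k')$ for a subring $k'\subset k$, and $k'$ is a field because $k$ is algebraic over $\F_p$.

As $p\geq3$, the form $d\eta_2$ belongs to our basis. By Theorem \ref{thm:curves} and Lemma \ref{lem:compose}, the field $k'$ contains $\mu^2\lambda$ for all $\mu\in\F_{q^2}^*$. It therefore contains all squares of $\F_{q^2}$, and in particular $\F_q$. This holds for every $q=p^r$ with $r\geq2$, so $k'=k$.

The image of $R[p^\infty]$ is thus a two-sided ideal in the simple ring $\Mat_{p-1}(k)$. If it were zero, then $\Mat_{p-1}(k)$ would be a quotient of $R/R_{\tors}$, since torsion prime to $p$ acts trivially on $V$. This is impossible by Lemma \ref{lem:diagonal}.
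\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:surjective}, some element of $R[p^\infty]$ acts as the identity on $V$. It comes from a torsion class over a finite field, so by Theorem \ref{thm:CSS} it has only finitely many distinct powers. One of them is a projector $e\in R[p^\infty]$, which again acts as the identity on $V$.

The ring $\Lambda=eRe$ is killed by a power of $p$, so (1) follows from Corollary \ref{cor:torsion}. The map $\Lambda\to\End_k(V)$ is surjective. In particular, $V$ is a simple right $\Lambda$-module.

\begin{claim}\label{claim:length}
The right $\Lambda$-module $\Lambda[p]$ has length at most $p-1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:length}]
Let $Y=S\times S$. For a sheaf $\mathcal G$ as in Theorem \ref{thm:log}, write $\mathsf H^b(\mathcal G)$ for the image of the projector $(e\times{}^te)^*$ on $H^b(Y,\mathcal G)$. This is a right $\Lambda$-module, with $\Gamma$ acting as $(\Gamma\times{}^te)^*$. By \eqref{eq:lieberman} and Theorem \ref{thm:log}, the module $\Lambda[p]$ is a quotient of $\mathsf H^1(\nu)$.

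Apply Corollary \ref{cor:torsion} to $e$ and to ${}^te$. The K\"unneth formula shows that $\mathsf H^1(\Omega^2)=0$, that the complex $(\mathsf H^0(\Omega^\bullet),d)$ is acyclic, and that
\[
\mathsf H^0(\Omega^2)=e^*H^0(S,\Omega^1)\otimes_k({}^te)^*H^0(S,\Omega^1)\simeq V\otimes_k({}^te)^*V .
\]
Here $\Lambda$ acts on the first factor, so this module has length at most $p-1$.

By acyclicity, $d\colon\mathsf H^0(\Omega^2)\to\mathsf H^0(B^3)$ is onto. The first sequence in \eqref{eq:sheaves} therefore embeds $\mathsf H^1(Z^2)$ into $\mathsf H^1(\Omega^2)=0$. The second sequence then shows that $\mathsf H^1(\nu)$ is a quotient of $\mathsf H^0(\mathcal J)\subset\mathsf H^0(\Omega^2)$. This proves the claim.
\end{proof}

Each quotient $\Lambda[p^{i+1}]/\Lambda[p^i]$ embeds into $\Lambda[p]$. Hence $\Lambda$ has finite length, and $\Lambda/p$ has the same length as $\Lambda[p]$. The quotient $\End_k(V)$ of $\Lambda/p$ already has length $p-1$, so
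\begin{equation}\label{eq:modp}
\Lambda/p\xrightarrow{\ \sim\ }\End_k(V).
\end{equation}

\begin{claim}\label{claim:order}
We have $pe=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:order}]
A nonzero left or right $\Lambda$-module has a nonzero submodule killed by $p$. By \eqref{eq:modp}, this submodule is a vector space over $k$. So every $\Lambda$-module with finitely many elements is zero.

Let $P=(S,e)$ and let $B$ be a smooth projective curve. The $\Lambda$-modules $\Hom(P,M(B))$ and $\Hom(M(B)(1),P)$ are subgroups of $\Pic(S\times B)$ killed by a fixed power of $p$. They are finite, hence zero. In the notation of Lemma \ref{lem:diagonal}, every term of $pe=\sum_i(e\beta_i)(\alpha_ie)$ therefore vanishes.
\end{proof}

By \eqref{eq:modp} and Claim \ref{claim:order}, the map $\Gamma\mapsto\Gamma^*$ is an anti-isomorphism $\Lambda\to\End_k(V)$. Transposing matrices gives (2).

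Algebraically trivial cycle classes form a divisible group, so they act trivially on $V$. The bijection in (2) thus factors as $\Lambda\to\Griff^2(S\times S)\to\End_k(V)$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:phantom}]
Let $t\in\Lambda$ be the projector that fixes $d\eta_2$ and kills the other $d\eta_i$, and put $T:=(S,t)$. Then $\End(T)=t\Lambda t$, and the action on $d\eta_2$ identifies this ring with $k$. The surface $S$, the class $t$ and the relation $t\circ t=t$ are defined over a finite field. The cohomology of $T$ vanishes by Corollary \ref{cor:torsion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KS}]
For a field $\F$ of characteristic $p$ we have $\End(T_\F)=k\otimes_{\F_p}\F$. If $\F=\F_{p^n}$, this is a product of $n$ fields, which gives the first assertion. If $\F$ is algebraically closed, it is the ring of locally constant $\F$-valued functions on the profinite set of embeddings $k\to\F$. This set is homeomorphic to $\widehat\Z$, a Cantor set. So every nonzero summand of $T_\F$ is decomposable, and $M(S)_\F$ has decompositions into arbitrarily many nonzero summands.

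By Theorem \ref{thm:CSS} and Lemma \ref{lem:diagonal}, the classes in $R$ that come from a given finite field form a subring whose additive group is finitely generated. Hence $R\otimes\F$ is a union of finite-dimensional $\F$-algebras. It follows that every indecomposable summand of $M(S)_\F$ has a local endomorphism ring. If $M(S)_\F$ were a sum of $m$ such summands, then by the Krull--Schmidt--Azumaya theorem no decomposition could have more than $m$ nonzero terms. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bass}]
The exterior product is a ring homomorphism
\[
\Phi\colon k\otimes_{\F_p}k=\End(T)\otimes\End(T)\longrightarrow\End(T\otimes T)\subset\CH^4(S^4).
\]
Suppose that $\Phi$ is not injective. Then it is not injective on $\F\otimes_{\F_p}\F$ for some $\F=\F_{p^n}$. After extending coefficients to $\F$, this algebra becomes a product of $n^2$ copies of $\F$. Its primitive idempotents are the $t_a\otimes t_b$, where $t_1,\dots,t_n$ are the primitive idempotents of $\End(T_\F)$. The kernel is a nonzero ideal, so it contains some $t_a\otimes t_b$. This gives (2).

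Suppose now that $\Phi$ is injective. Choose $k_0=\F_{p^m}$, with $4\mid m$, over which the objects of \S\ref{sec:surface}, the correspondence $\Sigma$ and the projector $t$ are defined. Let $S_0$ be the resulting model of $S$. The identification $\End(T)=k$ and the map $\Phi$ are then equivariant for the Galois group of $k/k_0$.

Let $r\geq2$ be prime to $p$, let $q=p^r$, and let $k_r/k_0$ be the extension of degree $r$. Over $k_r$, the Frobenius endomorphisms of $E$ and of the Jacobian $J$ of \S\ref{sec:curves} are both equal to $p^{mr/2}$. So all homomorphisms $J\to E$ are defined over $k_r$. Since $C$ has the rational point $(0,1)$, the triples $(\phi_1,\phi_2,c)$ and the correspondences of Lemma \ref{lem:compose} can be chosen over $k_r$. As in the proof of Theorem \ref{thm:surjective}, it follows that every element of $\F_q\subset\End(T)$ comes from a cycle over $k_r$.

The $r$ primitive idempotents of $\F_q\otimes_{\F_p}\F_q$ are fixed by the diagonal Galois action. Their images under $\Phi$ are therefore $r$ distinct Galois invariant $p$-torsion classes that come from $k_r$. As $r$ is prime to $p$, pushing forward shows that they come from $\CH^4(S_0^4)$. The kernel of $\CH^4(S_0^4)\to\CH^4(S^4)$ is torsion, so $\CH^4(S_0^4)$ has at least $r$ torsion elements. Letting $r$ grow gives (1).
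\end{proof}

\end{document}
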